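\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\title{Self-similarity for coagulation equations\\ with convex kernels of degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\proof{\noindent{\bf Proof:}\hskip10pt}
\def\QED{\hfill $\Box$\medskip}
\def\R{\mathbb{R}}
\def\e{{\rm e}}
\def\dd{{\rm d}}
\def\PP{\mathcal{P}}
\def\LL{\mathcal{L}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We study Smoluchowski's coagulation equation when the kernel is convex, non-decreasing and homogeneous of degree one, for instance $\max(x,y)$ or $(x^p+y^p)^{1/p}$ with $p\geq 1$. We show that the equation preserves the convex order, and deduce the scaling hypothesis for all these kernels, with no smallness assumption. There is a critical rate $v_*$ such that self-similar solutions with unit mass and typical size $\e^{vt}$ exist if and only if $v\geq v_*$, and they are unique up to dilation. The slowest one attracts every solution with a finite moment of order $\gamma_*=v_*/(v_*-1)$. The domain of attraction of each of the others is characterized by regular variation. The critical order satisfies $2\leq\gamma_*<3$, and it takes the classical value $2$ only for the additive kernel.
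\vskip 2mm
\noindent{\bf Keywords:} Coagulation equations, scaling hypothesis, convex order, eternal solutions, regular variation.

\noindent{\bf A.M.S. Classification} Primary: 45K05; Secondary: 35B40, 82C21.
\end{abstract}

\section{Introduction}

In the mean-field model of Smoluchowski \cite{Smol}, two particles with sizes $x$ and $y$ merge at rate $K(x,y)$ into a particle with size $x+y$. If $c_t(\dd x)$ is the concentration of particles at time $t$, then for suitable test functions $\varphi$,
\begin{equation}\label{smol}
\frac{\dd}{\dd t}\int\varphi\,\dd c_t=\frac12\iint\big(\varphi(x+y)-\varphi(x)-\varphi(y)\big)K(x,y)\,c_t(\dd x)c_t(\dd y)\,.
\end{equation}
This formulation covers both discrete and continuous sizes. A central question is the {\it scaling hypothesis}: for a homogeneous kernel, the size distribution should forget its initial state and approach a self-similar form. We refer to van Dongen and Ernst \cite{vDE} and to the surveys \cite{Aldous,Leyvraz}.

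The question is well understood for the constant, additive and multiplicative kernels, for which Laplace transforms reduce \eqref{smol} to an ODE or to a quasi-linear PDE. Bertoin \cite{Bertoin} showed that the same method solves two models in which particles aggregate by means of arms; one of them reproduces, for Poisson numbers of arms and after a change of time, Golovin's solution for the kernel $x+y$. For this kernel, Bertoin \cite{Eternal} described all eternal solutions by a L\'evy--Khintchine formula, and Menon and Pego \cite{MP} found all self-similar solutions and their domains of attraction. With unit mass, the typical size of these solutions is $\e^{vt}$ for some $v\geq 2$. The one with $v=2$ attracts all data with a finite second moment, and the others attract data with regularly varying tails. Menon and Pego conjectured that analogous results hold for general homogeneous kernels.

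Less is available without an explicit formula. In degree less than one, self-similar solutions were constructed in \cite{EMR,FL05}. Uniqueness has been proved for kernels close to a constant \cite{NTV} and for inverse power laws \cite{Lau}, and convergence for bounded perturbations of the constant kernel \cite{CT}. Degree one is the borderline with gelation, and it has a further difficulty: dimensional analysis does not determine the growth rate $v$. For a class of kernels comparable to $x+y$, Bonacini, Niethammer and Vel\'azquez \cite{BNV} constructed self-similar solutions with sufficiently heavy tails. We know of no uniqueness or convergence theorem for such kernels other than $x+y$ itself.

Our purpose is to prove the scaling hypothesis for all kernels of degree one that are convex and non-decreasing in each variable. Examples are
$$\max(x,y)\,,\qquad (x^p+y^p)^{1/p}\quad(p\geq1)\,,\qquad x+y-\theta\frac{xy}{x+y}\quad(0\leq\theta\leq1)\,.$$
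Normalize $K(0,1)$ and the total mass to be $1$. We shall find a number $v_*\in(3/2,2]$ such that a self-similar solution with rate $v$ exists if and only if $v\geq v_*$, and is then unique up to dilation. The critical solution attracts all data with a finite moment of order $\gamma_*=v_*/(v_*-1)$. The solution with rate $v>v_*$ attracts exactly the data for which the mass carried by sizes larger than $z$ varies regularly with index $-1/(v-1)$. No other non-degenerate scaling limit is possible. So the picture of Menon and Pego persists, with one correction: unless $K$ is additive, we have $\gamma_*>2$, and a finite second moment does not ensure convergence to the critical solution.

Section 2 provides the substitute for solvability. In Section 2.2 we show that \eqref{smol} preserves the convex order between concentrations. Integrated tails were used by Fournier and Lauren\c{c}ot \cite{FL06} to prove well-posedness; here we integrate once more, and the linearized equation then satisfies a maximum principle. In Section 2.3 we deduce that the typical size always grows exponentially faster than an isolated large particle.

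Eternal solutions are studied in Section 3. We attach a L\'evy measure to each of them, in the spirit of \cite{Eternal}, and prove two uniqueness statements. In logarithmic size, self-similar solutions of degree one are travelling waves (see \cite{HNV}), and the arguments of Sections 3.2 and 3.3 adapt the squeezing method of Fife and McLeod \cite{FM} and Chen \cite{Chen}, and the sliding method as used by Berestycki and Hamel \cite{BH}. The main results, Theorems \ref{T1} and \ref{T2}, are given in Section 4, which ends with the values of the exponents, some examples and the limits of the method.

\section{The convex order}

\subsection{Setting}

Throughout, $K:[0,\infty)^2\to[0,\infty)$ is continuous and symmetric, $K(rx,ry)=rK(x,y)$ for $r>0$, the map $x\mapsto K(x,y)$ is convex and non-decreasing, and $K(0,1)=1$. It follows that $\partial_xK$ increases to $1$ as $x\to\infty$, and that
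$$\max(x,y)\leq K(x,y)\leq x+y\,,\qquad 0\leq\partial_xK\leq1\,.$$

We work with the mass distribution $\mu(\dd x)=x\,c(\dd x)$, an element of the space $\PP$ of probability measures on $(0,\infty)$ endowed with weak convergence. For $z>0$, set
$$U_\mu(z):=\int(1-z/x)^+\mu(\dd x)=\int(x-z)^+c(\dd x)\,,\qquad H_\mu(z):=\mu((z,\infty))\,,$$
and $E_\mu:=H_\mu-U_\mu$. The map $\mu\mapsto U_\mu$ is a bijection from $\PP$ onto the convex functions with $U(0+)=1$ and $U(\infty)=0$, and weak convergence corresponds to uniform convergence. The right derivative of $U_\mu$ is $-E_\mu(z)/z$, and
$$U_\mu(z)\leq H_\mu(z)\leq 2U_\mu(z/2)\,,\qquad 0\leq E_\mu\leq\min(H_\mu,1-U_\mu)\,.$$
We write $\mu\preceq\tilde\mu$ when $U_\mu\leq U_{\tilde\mu}$; this is the convex order between the concentrations. The image of $\mu$ under $x\mapsto rx$ is denoted by $D_r\mu$. The {\it typical size} $s(\mu)$ is the unique solution to $U_\mu(s)=1/2$. It is continuous on $\PP$, and $s(D_r\mu)=rs(\mu)$.

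Next, let
$$\Delta_z(x,y):=(x+y-z)^+-(x-z)^+-(y-z)^+=\min\big(x,y,z,(x+y-z)^+\big)\,,$$
$$j_z(x,y):=\frac{K(x,y)\Delta_z(x,y)}{xy}\in[0,2]\,,\qquad J_\mu(z):=\frac12\iint j_z\,\dd\mu\,\dd\mu\in[0,1]\,.$$
A {\it solution} is a continuous path $(\mu_t)_{t\in I}$ in $\PP$ such that
\begin{equation}\label{eqU}
\partial_tU_{\mu_t}(z)=J_{\mu_t}(z)\,,\qquad z>0\,.
\end{equation}
This is \eqref{smol} for $\varphi(x)=(x-z)^+$, together with conservation of mass. We shall have $I=[0,\infty)$ or $I=\R$, and in the second case the solution is called {\it eternal}. We abbreviate $U_t,H_t,E_t,J_t$ and $s(t)$, and use tildes for a second solution. Note that $U_t$ and $s(t)$ are non-decreasing in $t$, and that dilations and time shifts of solutions are solutions. We call $\pi\in\PP$ a {\it profile with rate $v$} if $(D_{\e^{vt}}\pi)_{t\in\R}$ is a solution.

Integrating \eqref{eqU} against $\varphi''(z)\dd z$ gives \eqref{smol} whenever $\varphi(0)=0$ and $\varphi''$ is integrable. If $\varphi(x)=xg(x)$ with $g$ and $xg'$ bounded, this reads
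\begin{equation}\label{eqg}
\frac{\dd}{\dd t}\int g\,\dd\mu_t=\iint\frac{K(x,y)}{y}\big(g(x+y)-g(x)\big)\mu_t(\dd x)\mu_t(\dd y)\,.
\end{equation}

We shall often use the following observation. Let a continuous function of $(z,t)$ be negative at the initial time, and also for $z$ near $0$ and $\infty$, locally uniformly in $t$. Then either it stays negative, or there is a first time $t$ at which it vanishes at some $z\in(0,\infty)$. At such a {\it contact point}, it is maximal in $z$ and its left difference quotients in time are non-negative. The letter $C$ denotes positive constants that may change from line to line, and $f\asymp g$ means that $f/g$ is bounded away from $0$ and $\infty$.

\subsection{A comparison principle}

Fix $y,z>0$ and consider $F(x)=F_{y,z}(x):=K(x,y)\Delta_z(x,y)$. On $(0,z)$, this is the product of two non-negative, non-decreasing convex functions. On $(z,\infty)$, it equals $\min(y,z)K(x,y)$. Hence
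\begin{equation}\label{key}
\mbox{\it the finite signed measure $F''$ is non-negative on $(0,\infty)\setminus\{z\}$.}
\end{equation}
For $\nu\in\PP$ and $W$ bounded and locally Lipschitz, we define
$$\LL_yW(z):=\int W\,\dd F''_{y,z}\,,\qquad \LL_\nu W(z):=\int\LL_yW(z)\,\frac{\nu(\dd y)}{y}\,.$$
By \eqref{key}, if $W\leq\tilde W$ with equality at $z$, then $\LL_yW(z)\leq\LL_y\tilde W(z)$.

\begin{lemma}\label{L1}
{\rm (i)} If $\nu=(\mu+\tilde\mu)/2$, then $J_\mu-J_{\tilde\mu}=\LL_\nu(U_\mu-U_{\tilde\mu})$.

\noindent{\rm (ii)} We have $\LL_\nu1\leq1-2U_\nu$.

\noindent{\rm (iii)} Let $w(z)=\min(1,z^{-\kappa})$ with $\kappa\geq0$. Then $\LL_\nu w\leq C_\kappa$, and for $z\geq2$ and $0<\eta\leq1/2$,
$$\LL_\nu w(z)\leq(1+\kappa+C_\kappa\eta)\,w(z)+4\eta^{-1}H_\nu(\eta z)\,.$$
\end{lemma}

\proof (i) We have $F(x)=F'(0+)x+\int(x-u)^+F''(\dd u)$. As the concentrations $c$ and $\tilde c$ have the same mass, this gives $\int F\,\dd(c-\tilde c)=\LL_y(U_\mu-U_{\tilde\mu})(z)$. It remains to integrate against $(c+\tilde c)(\dd y)/2$ and to use the symmetry of $K\Delta_z$.

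(ii) The quantity $\LL_y1(z)=F'(\infty)-F'(0+)$ equals $y$ for $y<z$ and $z-y$ for $y\geq z$. Thus $\LL_\nu1(z)=\nu((0,z))-U_\nu(z)\leq1-2U_\nu(z)$.

(iii) Write $\LL_yw(z)=\int(w-w(z))\,\dd F''+w(z)\LL_y1(z)$. The interval $[z,\infty)$ gives a non-positive contribution to the integral. If $y<z$, then $F''$ vanishes on $(0,z-y)$ and gives mass $F'(z-)\leq z+2y$ to $[z-y,z)$, so
$$\LL_yw(z)\leq(z+2y)\big(w(z-y)-w(z)\big)+y\,w(z)\,.$$
If $y\geq z$, then $F''((0,z))\leq2z$ and $\LL_yw(z)\leq2z$. Therefore $\LL_yw(z)\leq4y/\eta$ for $y>\eta z$. For $y\leq\eta z$, the displayed bound is at most $C_\kappa y$, and at most $(1+\kappa+C_\kappa\eta)\,y\,w(z)$ when $z\geq2$. \QED

\begin{lemma}\label{L2}
Each $\mu_0\in\PP$ is the starting point of a unique solution on $[0,\infty)$. If $U_0\leq\tilde U_0+\varepsilon$ with $\varepsilon\geq0$, then $U_t\leq\tilde U_t+\varepsilon\e^t$ for all $t\geq0$. In particular, the flow is continuous on $\PP$ and preserves the order $\preceq$.
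\end{lemma}

\proof Take $\varepsilon'>\varepsilon$ and $\lambda>1$. At a contact point of $U_t-\tilde U_t-\varepsilon'\e^{\lambda t}$, Lemma \ref{L1} would give
$$\lambda\varepsilon'\e^{\lambda t}\leq J_t(z)-\tilde J_t(z)\leq\varepsilon'\e^{\lambda t}\LL_\nu1(z)\leq\varepsilon'\e^{\lambda t}\,,$$
which is absurd. This proves the inequality, and hence uniqueness.

Since $K\leq x+y$, Theorem 2.1 of Norris \cite{Norris} provides a global mass-conserving solution whenever $\int(1+x)^2c_0(\dd x)<\infty$. For general $\mu_0$, approximate by such data. The corresponding functions $U_t$ form a Cauchy sequence for the uniform norm, locally uniformly in $t$. The limit solves \eqref{eqU} because $j_z$ is bounded and continuous. \QED

\subsection{Growth of the typical size}

A particle that is much larger than the others sweeps up mass at a rate equal to its size, so it grows like $\e^t$. The next lemma is a nonlinear version of this remark.

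\begin{lemma}\label{L3}
If $U_0(z_0)\geq m$ for some $m\in(0,1)$, then
$$U_t(z)\geq\frac{m\e^t}{1-m+m\e^t}-\frac{mz}{z_0}\,,\qquad t\geq0,\ z>0\,.$$
As a consequence, for every $t\in I$ and $u\geq0$,
\begin{eqnarray}
&&1-U_{t+u}(z)\leq\e^{-u}+z/s(t)\,,\label{left}\\
&&U_t(z)\geq3\e^{-u}\ \Longrightarrow\ s(t+u)\geq z\e^u/12\,,\label{push}\\
&&H_t\big(26\,\e^{-u}s(t+u)\big)\leq6\e^{-u}\,.\label{back}
\end{eqnarray}
\end{lemma}

\proof Put $n=m/z_0$, so that $U_0(z)\geq m-nz$ for all $z$. Let $\ell'=\theta\ell(1-\ell)$ with $0<\theta<1$ and $0<\ell(0)<m$. At a contact point of $\ell(t)-nz-U_t(z)$, the line $\ell(t)-nz$ supports the convex function $U_t$, and so $\mu_t((z,\infty))\leq\ell(t)\leq\mu_t([z,\infty))$. We may thus split $\mu_t$ into a part with mass $\ell(t)$ carried by $[z,\infty)$ and a part with mass $1-\ell(t)$ carried by $(0,z]$. Since $j_z(x,y)\geq1$ for $y\leq z\leq x$, we get $J_t(z)\geq\ell(t)(1-\ell(t))>\ell'(t)$, a contradiction. Now let $\theta\to1$ and $\ell(0)\to m$.

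The choice $m=1/2$ gives \eqref{left}. For $m=3\e^{-u}$, the logistic term at time $u$ is at least $3/4$, which gives \eqref{push}. Hence $U_t(13\e^{-u}s(t+u))<3\e^{-u}$, and \eqref{back} follows. \QED

\begin{lemma}\label{L4}
{\rm (i)} For every $d>0$ there is $\varepsilon(d)>0$ such that $U_{t+1}(d\,s(t))\geq\varepsilon(d)$ for all solutions and all $t\in I$.

\noindent{\rm (ii)} There are constants $a\in(0,1]$ and $C$ such that for all solutions,
\begin{equation}\label{speed}
s(t+u)\geq C^{-1}\e^{(1+a)u}s(t)\,,\qquad t\in I,\ u\geq0\,.
\end{equation}
\end{lemma}

\proof (i) Suppose that $U_t(z)\geq m$ and let $h>0$. Then $H_{t'}(z)\geq m$ for all $t'\geq t$. If $H_{t'}(2z)\geq m/2$ for some $t'\in[t,t+h]$, then $U_{t+h}(3z/2)\geq m/8$. Otherwise $\mu_{t'}((z,2z])\geq m/2$ throughout this interval. As $j_{3z/2}\geq1/4$ on $(z,2z]^2$, we then get $U_{t+h}(3z/2)\geq hm^2/32$. The claim follows by iterating this step $N$ times with $h=1/N$, where $(3/2)^N\geq d$.

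(ii) Take $d=12\e^2$ and write $\varepsilon(d)=3\e^{-u}$. By \eqref{push}, $s(t+T)\geq\e^{T+1}s(t)$ with $T=1+u$. Iterate, and take $a=1/T$. \QED

Set $\hat\mu_t:=D_{1/s(t)}\mu_t$. We call a solution {\it tight} if $\sup_{t\in I}H_t(Ls(t))\to0$ as $L\to\infty$.

\begin{lemma}\label{L5}
For a tight solution, $s(t+1)\leq Cs(t)$ and the family $(\hat\mu_t)_{t\in I}$ is relatively compact in $\PP$. Moreover $E_t(zs(t))$ is bounded away from $0$ for $z$ in a compact subset of $(0,\infty)$ and $t-1\in I$.
\end{lemma}

\proof Choose $L$ such that $U_t(Ls(t))\leq1/4$ for all $t$. Since $J\leq1$, we get $s(t+1/4)\leq Ls(t)$, whence the first claim. Then \eqref{left} gives $1-U_t(zs(t))\leq\e^{-u}+C^{u+1}z$ whenever $t-u\in I$. As compact time intervals cause no difficulty, this rules out an escape of mass to $0$. Finally, $E_t(z)\geq(U_t(z)-U_t(Lz))/L$ for every $L>1$ by convexity, and the last claim follows from Lemma \ref{L4}(i) and tightness. \QED

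Consider a tight solution and a sequence $t_n\to\infty$; if the solution is eternal, any sequence will do. By Lemmas \ref{L2} and \ref{L5} and a diagonal argument, there is a subsequence along which $D_{1/s(t_n)}\mu_{t_n+t}$ converges for every $t\in\R$. The limit is a tight eternal solution with typical size $1$ at time $0$, which we call a {\it limit point}.

\section{Eternal solutions}

\subsection{The L\'evy measure}

Far above the typical size, both the size of a particle and the mass carried by such particles should grow like $\e^t$. We compensate for these two effects by setting
$$\Lambda_t:=\e^{-t}D_{\e^{-t}}\mu_t\,.$$
Let $k_0:=8/a$ and $f_k(x):=(x/(1+x))^k$. Write $\mathcal G$ for the space of $C^2$ functions on $(0,\infty)$ that vanish near $0$ and are constant near $\infty$. Given $t\in I$ and $z\geq s(t)$, define for $u\geq0$ with $t-u\in I$
$$Y_g(u):=\e^u\int g(x\e^u/z)\,\mu_{t-u}(\dd x)=\e^t\int g(x\e^t/z)\,\Lambda_{t-u}(\dd x)\,.$$

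\begin{lemma}\label{L6}
Let $k\geq k_0$ and $g\in\mathcal G$. With constants that do not depend on the solution or on $(z,t)$, we have for $0\leq u\leq u'$
\begin{eqnarray}
&&Y_{f_k}(u)+(s(t)/z)^k\ \asymp\ Y_{f_k}(0)+(s(t)/z)^k\,,\label{Y1}\\
&&|Y_g(u')-Y_g(u)|\leq C_g\,\e^{-au/4}\,.\label{Y2}
\end{eqnarray}
\end{lemma}

\proof Write $f=f_k$, and let $g$ be either $f$ or an element of $\mathcal G$. Then $|g|+x|g'|+x^2|g''|\leq Cf$. Set $G(x)=g(x)+xg'(x)$. For $y\leq x$, Taylor's formula and the bounds $x\leq K\leq x+y$ give
$$\frac Ky\big(g(x+y)-g(x)\big)+\frac Kx\big(g(x+y)-g(y)\big)=G(x)+G(y)+O\Big(f(x)\frac yx+f(y)\Big)\,,$$
and we also have $f(y)\leq f(x)\min\big(1,2y/\min(x,1)\big)$. We apply this to \eqref{eqg}, after a dilation by $z':=z\e^{-u}$. The terms in $G$ cancel against the derivative of the test function and of the factor $\e^u$, and we obtain
$$|Y_g'(u)|\leq C\e^u\int f(x/z')\,\psi(\min(x,z'))\,\mu_{t-u}(\dd x)\,,$$
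where $\psi(x):=\int\min(1,y/x)\,\mu_{t-u}(\dd y)$ is non-increasing. Splitting the integral at a point $x_1\leq z'$ yields
$$|Y_g'(u)|\leq C\psi(x_1)Y_f(u)+C\e^u(x_1/z')^k\,.$$

Choose $x_1=s(t)\e^{-u-au/4}$ and $x_0=26\,\e^{-u/2}s(t-u/2)$. By \eqref{speed}, $x_0/x_1\leq C\e^{-au/4}$, and by \eqref{back}, $H_{t-u}(x_0)\leq6\e^{-u/2}$. Hence $\psi(x_1)\leq x_0/x_1+H_{t-u}(x_0)\leq C\e^{-au/4}$. Since $ak\geq8$, we also have $\e^u(x_1/z')^k\leq\e^{-u}(s(t)/z)^k$. Thus
$$|Y_g'(u)|\leq C\e^{-au/4}\big(Y_f(u)+(s(t)/z)^k\big)\,.$$
For $g=f$ this implies \eqref{Y1}. As $Y_f(0)\leq1$, it then implies \eqref{Y2}. \QED

Consider an eternal solution and $z>0$. By \eqref{speed}, $z\e^t\geq s(t)$ for all sufficiently negative $t$. So \eqref{Y2} shows that $\int g\,\dd\Lambda_t$ converges as $t\to-\infty$ for every $g\in\mathcal G$. By \eqref{Y1}, $\Lambda_t((z,\infty))\to0$ as $z\to\infty$ uniformly in $t\leq0$. There is therefore a measure $\Lambda$ on $(0,\infty)$ such that the tails of $\Lambda_t$ converge to the finite function $\bar\Lambda(z):=\Lambda((z,\infty))$ at its continuity points. We call $\Lambda$ the {\it L\'evy measure} of the solution.

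For $v>1$ and $\tau\in\R$, define $(S^v_\tau\mu)_t:=D_{\e^{-v\tau}}\mu_{t+\tau}$. The L\'evy measure of $S^v_\tau\mu$ has tail $\e^\tau\bar\Lambda(z\e^{(v-1)\tau})$. Hence $\Lambda$ is preserved by all the maps $S^v_\tau$ if and only if
\begin{equation}\label{power}
\bar\Lambda(z)=Az^{1-\gamma}\quad\hbox{for some }A\geq0\,,\qquad\hbox{where }\gamma=\frac v{v-1}\,.
\end{equation}

\begin{lemma}\label{L7}
{\rm (i)} For an eternal solution, $k>k_0$ and $z\geq s(t)$, we have
\begin{equation}\label{tail}
H_t(z)\leq C\e^t\int f_k(x\e^t/z)\,\Lambda(\dd x)+C(s(t)/z)^k\,.
\end{equation}
For a solution on $[0,\infty)$, the same bound holds with $\mu_0$ in place of $\Lambda$.

\noindent{\rm (ii)} If a tight solution on $[0,\infty)$ has along $t_n\to\infty$ a limit point with L\'evy measure $\Lambda$, then $\e^{t_n}H_0(z\,s(t_n)\e^{-t_n})\to\bar\Lambda(z)$ at every continuity point.

\noindent{\rm (iii)} If an eternal solution satisfies \eqref{power} with $A>0$, and $s(t)\leq C_0\e^{vt}$ for all $t$, then uniformly as $z\e^{-vt}\to\infty$,
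$$H_t(z)\sim A\e^{\gamma t}z^{1-\gamma}\,,\qquad U_t(z)\sim\gamma^{-1}A\e^{\gamma t}z^{1-\gamma}\,.$$
\end{lemma}

\proof (i) We have $H_t(z)\leq2^kY_{f_k}(0)$. Apply \eqref{Y1} with $u=t$ if $I=[0,\infty)$, and with $u\to\infty$ if $I=\R$. The passage to the limit is legitimate because $Y_{f_{k_0}}$ is bounded and $f_k/f_{k_0}$ vanishes at $0$.

(ii) The solution $t\mapsto D_{1/s(t_n)}\mu_{t_n+t}$ starts at time $-t_n$, where its compensated measure has tail $\e^{t_n}H_0(zs(t_n)\e^{-t_n})$. As \eqref{Y2} is uniform in $n$, the limits $n\to\infty$ and $t\to-\infty$ can be interchanged.

(iii) Define $u$ by $z\e^{-vt}=C_0\e^{(v-1)u}$. The solution $S^v_{t+u}\mu$ satisfies the same hypotheses as $\mu$. Applying \eqref{Y2} to it at the point $(C_0,0)$ gives, for $g\in\mathcal G$,
$$\e^u\int g(x/z)\,\mu_t(\dd x)=\int g(x/C_0)\,\Lambda(\dd x)+O(\e^{-au/4})\,.$$
Now bound the indicator of $(1,\infty)$ from above and from below by elements of $\mathcal G$, and use $(v-1)(\gamma-1)=1$. This gives the estimate for $H_t$. The one for $U_t(z)=z\int_z^\infty H_t(x)x^{-2}\dd x$ follows. \QED

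We call a solution {\it light} if $H_t(z)\leq C(s(t)/z)^k$ for some $k>k_0$ and all $z,t$. By \eqref{tail}, an eternal solution with $\Lambda=0$ is light, with any exponent $k>k_0$. Conversely, a light eternal solution has $\Lambda=0$, because $\e^{-t}H_t(z\e^t)\leq C\e^{(ak-1)t}z^{-k}$ for $t\leq0$.

\subsection{Stability and strict monotonicity}

We first show that a small defect in the order between two solutions can be traded for a small dilation. Let $\mu$ and $\tilde\mu$ be tight solutions on the same interval $I$. We consider two sets of assumptions, each with its own weight $w$.

\medskip
\noindent{\bf (a)} For some $v>1$ and $k>\kappa>1/(v-1)$, we have $\tilde s(t+u)\geq C^{-1}\e^{vu}\tilde s(t)$, $H_t(z)\leq C(s(t)/z)^k$ and $\tilde H_t(z)\leq C(\tilde s(t)/z)^k$ for all $t\in I$, $u\geq 0$ and $z>0$. We then set $w(z)=\min(1,z^{-\kappa})$.

\medskip
\noindent{\bf (b)} We have $U_t(z)\leq\tilde U_t(z)$ for all $t\in I$ and $z\geq C\tilde s(t)$. We then set $w\equiv1$ and $\kappa=0$.

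\medskip
\noindent Note that two light solutions satisfy (a) with $v=1+a$, and that the constants in (a) do not change when either solution is dilated.

\begin{lemma}\label{L8}
Assume {\rm (a)} or {\rm (b)}. There are $B,\omega,\varepsilon_0>0$, which depend only on the constants in the assumption and on the bounds of Lemma \ref{L5} for $\tilde\mu$, with the following property. If $t_0-2\in I$, $0<\varepsilon\leq\varepsilon_0$, and
$$U_{t_0}(z)\leq\tilde U_{t_0}(z)+\varepsilon\,w(z/\tilde s(t_0))\qquad\hbox{for all }z>0\,,$$
then for all $t\geq t_0$ and $z>0$,
$$U_t(z)\leq\tilde U_t(z\e^{-B\varepsilon})+2\varepsilon\e^{-\omega(t-t_0)}\,.$$
In particular, $s(t)\leq C\tilde s(t)$ for $t\geq t_0$, and $\limsup_{t\to\infty}s(t)/\tilde s(t)\leq\e^{B\varepsilon}$.
\end{lemma}

\proof In case (a), let $r(t)=\sup_{t_0\leq t'\leq t}\e^{v(t-t')}\tilde s(t')$, so that $\tilde s\leq r\leq C\tilde s$ and $r(t)\e^{-vt}$ is non-decreasing. In case (b), let $r=\tilde s$. Fix $\omega\in(0,1/2)$, with $\omega<\kappa(v-1)-1$ in case (a). For a constant $B_1$ to be chosen, set
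$$\varepsilon(t)=2\varepsilon\e^{-\omega(t-t_0)}\,,\quad h(t)=B_1\int_{t_0}^t\varepsilon(t')\,\dd t'\,,\quad B=\frac{2B_1}\omega\,,\quad\varepsilon_0=\min\Big(\frac18,\frac1B\Big)\,.$$
Thus $h\leq B\varepsilon\leq1$. We claim that
$$\delta_t(z):=U_t(z)-\tilde U_t(z\e^{-h(t)})<\varepsilon(t)\,w(z/r(t))\,.$$
This holds at time $t_0$, and for $z$ near $0$ and $\infty$ locally uniformly in $t$. Suppose that there is a contact point $(z,t)$, and dilate both solutions so that $r(t)=1$. Since $\delta_t\leq1/4$ and $\tilde\mu$ is tight, we have $s(t)\leq C\tilde s(t)$.

Let $L\geq2$. By Lemma \ref{L5}, there is $\theta=\theta(L)>0$ such that $\tilde E_{t'}\geq\theta$ on $[1/(3L),L]$ for $t'$ close to $t$. The variation of $h$ contributes non-positively to the time derivative of $\delta$, and it contributes at most $-\theta h'(t)$ when $1/L\leq z\leq L$. By Lemma \ref{L1}(i), the rest of this derivative is $\LL_\nu\delta_t(z)\leq\varepsilon(t)\LL_\nu w(z)$, where $\nu=(\mu_t+D_{\e^{h(t)}}\tilde\mu_t)/2$. Comparing with the left difference quotients of the barrier and dividing by $\varepsilon(t)$, we get
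\begin{equation}\label{contact}
\LL_\nu w(z)+\omega w(z)-\kappa v\,w(z){\bf 1}_{\{z>1\}}\ \geq\ \theta B_1{\bf 1}_{\{1/L\leq z\leq L\}}\,.
\end{equation}
We now exclude each possible position of $z$.

If $z<1/L$ and $L$ is large, then $U_\nu(z)\geq\tilde U_t(z)\geq3/4$, where the first inequality holds because $\delta_t(z)>0$. Hence $\LL_\nu w(z)\leq\LL_\nu1(z)\leq-1/2$, which contradicts \eqref{contact}.

Suppose that $z>L$ with $L$ large. In case (b), $\delta_t(z)\leq0$ and there is no contact. In case (a), $H_\nu(\eta z)\leq C(\eta z)^{-k}$. By Lemma \ref{L1}(iii), the left side of \eqref{contact} is at most
$$\big(1+\kappa+\omega-\kappa v+C_\kappa\eta+C\eta^{-k-1}L^{\kappa-k}\big)w(z)\,,$$
which is negative if we take first $\eta$ small and then $L$ large.

The choice of $L$ does not depend on $B_1$. For $1/L\leq z\leq L$, the left side of \eqref{contact} is at most $C_\kappa+\omega$, so it suffices to take $B_1>(C_\kappa+\omega)/\theta$. This proves the claim. The last two assertions follow from it and from Lemma \ref{L5}. \QED

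Next comes a strong form of the comparison principle.

\begin{lemma}\label{L9}
Let $\mu$ and $\tilde\mu$ be eternal solutions with $\mu_t\preceq\tilde\mu_t$ for all $t$, and $\mu_0\neq\tilde\mu_0$. Then there is $Z>0$ such that $U_t(z)<\tilde U_t(z)$ for all $t\geq0$ and $z\geq Z\e^t$.
\end{lemma}

\proof For $Z>0$, let $\chi_t(x)=((Z\e^t-x)^+)^2$. Since $K\leq x+y$ and $\chi_t$ is convex and non-negative,
\begin{equation}\label{chi}
K(x,y)\big(\chi_t(x+y)-\chi_t(x)\big)\geq-y\big(2x(Z\e^t-x)^++\chi_t(x)\big)\geq-y\,(\partial_t\chi_t+\chi_t)(x)\,.
\end{equation}
By \eqref{eqg}, $\e^t\int\chi_t\,\dd\mu_t$ is therefore non-decreasing. It is positive for very negative $t$, since then $Z\e^t\geq4s(t)$. As $Z$ is arbitrary, every $\mu_t$ charges every neighbourhood of $0$.

Now put $\delta_t=\tilde U_t-U_t\geq0$, and choose $Z$ such that $m(t):=\int\delta_t\chi_t\,\dd z$ is positive at $t=0$. Let $\varphi(x)=\int(x-z)^+\chi_t(z)\,\dd z$ and $\Phi(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y)$. The function $\Phi$ is non-negative and non-decreasing in $x$, and $\partial_x^2\Phi=\chi_t(x+y)-\chi_t(x)$. Hence $\partial_x^2(K\Phi)\geq K\partial_x^2\Phi$ in the sense of measures. With $\nu=(\mu_t+\tilde\mu_t)/2$, the argument of Lemma \ref{L1}(i) and \eqref{chi} give
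$$m'(t)=\int\delta_t\,\partial_t\chi_t\,\dd z+\int\frac{\nu(\dd y)}y\int\delta_t(x)\,\partial_x^2(K\Phi)(\dd x)\geq-m(t)\,.$$
So for every $t\geq0$ there is $z'<Z\e^t$ with $\delta_t(z')>0$.

Suppose that $\delta_t$ has a zero larger than $z'$, and let $z$ be the smallest one. As $\delta\geq0$ at all times, $0=\partial_t\delta_t(z)=\LL_\nu\delta_t(z)$. By \eqref{key}, $\LL_y\delta_t(z)\geq0$ for all $y$. For $y<z-z'$, the measure $F''_{y,z}$ has an atom of mass $K(z-y,y)$ at $z-y$, and so $\LL_y\delta_t(z)>0$. Since $\nu((0,z-z'))>0$, we reach a contradiction. \QED

\subsection{Two uniqueness statements}

For eternal solutions, we write $\mu\preceq\tilde\mu$ when $\mu_t\preceq\tilde\mu_t$ for all $t\in\R$.

\begin{lemma}\label{L10}
{\rm (i)} Any two light eternal solutions are dilates of one another.

\noindent{\rm (ii)} Let $\mu$ and $\tilde\mu$ be tight eternal solutions with $s\asymp\tilde s$ on $\R$, and let $\rho_0\geq0$. Suppose that for every $\rho>\rho_0$ there is $L$ such that $U_t(z)\leq\tilde U_t(z/\rho)$ for all $t$ and all $z\geq Ls(t)$. Then $\mu\preceq D_\rho\tilde\mu$ for every $\rho>\rho_0$.
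\end{lemma}

\proof We apply Lemma \ref{L8} to $\mu$ and a dilate $D_\rho\tilde\mu$. In (i) we use assumption (a). In (ii) we use assumption (b), whose constant is uniform for $\rho\geq\rho_1$ whenever $\rho_1>\rho_0$.

{\it Step 1: $\mu\preceq D_\rho\tilde\mu$ for large $\rho$.} Choose $R_1\geq1$ such that $\tilde U_t(\tilde s(t)/R_1)\geq1-\varepsilon_0$ for all $t$. Then choose $R$ so large that for every $R'\geq R$ and every $t$,
$$U_t(z)\leq\varepsilon_0\,w\big(z/(R's(t))\big)\qquad\hbox{for }z\geq R's(t)/R_1\,.$$
The hypothesis of Lemma \ref{L8} then holds at any time $t_0$ for the pair $(\mu,D_\rho\tilde\mu)$, with $\varepsilon=\varepsilon_0$, as soon as $\rho\geq Rs(t_0)/\tilde s(t_0)$. In (i), this shows that $s(t)/\tilde s(t)\leq Cs(t_0)/\tilde s(t_0)$ for all $t\geq t_0$. Exchanging the two solutions, we get $s\asymp\tilde s$ on $\R$. So in both cases one fixed $\rho$ works for all $t_0$. Letting $t_0\to-\infty$ gives $\mu\preceq D_{\rho\exp(B\varepsilon_0)}\tilde\mu$.

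{\it Step 2: improving the order.} Take $t_n\to-\infty$ along which the two solutions, both dilated by $1/\tilde s(t_n)$ and shifted by $t_n$, converge to eternal solutions $\nu$ and $\tilde\nu$. We claim that if $\mu\preceq D_\rho\tilde\mu$ and $\nu_0\neq D_\rho\tilde\nu_0$, with $\rho>\rho_0$ in case (ii), then $\mu\preceq D_{\rho'}\tilde\mu$ for some $\rho'<\rho$.

We may suppose that $\rho=1$. Let $B$ be a constant for Lemma \ref{L8} that is valid for all the pairs $(\mu,D_{\e^{-\eta}}\tilde\mu)$ with $\eta$ small, and put $\zeta=1/(8B)$. Because $\tilde E\leq\min(\tilde H,1-\tilde U)$, there is $L$ such that $\tilde E_t(z)\leq\zeta w(z/\tilde s(t))$ for all $z$ outside the window $[\tilde s(t)/L,L\tilde s(t)]$.

By \eqref{speed} and Lemma \ref{L9}, there is $T>0$ such that $U_{\tilde\nu_T}-U_{\nu_T}$ is positive on $[s(\tilde\nu_T)/L,\infty)$. Hence there is $\theta>0$ such that $\tilde U_t-U_t\geq\theta$ on the window at time $t=t_n+T$, for all large $n$. For small $\eta>0$, we have $\tilde U_t(z)-\tilde U_t(z\e^\eta)\leq2\eta\tilde E_t(z)\leq\theta$. Considering separately the window and its complement, we get at these times
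$$U_t(z)\leq\tilde U_t(z\e^\eta)+4\eta\zeta\,w(z\e^\eta/\tilde s(t))\qquad\hbox{for all }z>0\,.$$
Apply Lemma \ref{L8} to $(\mu,D_{\e^{-\eta}}\tilde\mu)$ from time $t_n+T$, and let $n\to\infty$. Since $4B\eta\zeta=\eta/2$, this gives $\mu\preceq D_{\e^{-\eta/2}}\tilde\mu$.

{\it Step 3: conclusion.} In (i), let $\rho_+$ be the smallest $\rho$ with $\mu\preceq D_\rho\tilde\mu$, and $\rho_-$ the largest $\rho$ with $D_\rho\tilde\mu\preceq\mu$. By Step 2 and its counterpart with the two solutions exchanged, $D_{\rho_+}\tilde\nu_0=\nu_0=D_{\rho_-}\tilde\nu_0$. Thus $\rho_+=\rho_-$.

In (ii), let $\rho_+$ be the infimum of the $\rho>\rho_0$ with $\mu\preceq D_\rho\tilde\mu$, and suppose that $\rho_+>\rho_0$. Pick $\rho_1\in(\rho_0,\rho_+)$. The function $U_{\tilde\nu_0}$ is positive by Lemma \ref{L4}(i), hence strictly decreasing. So for large $z$,
$$U_{\nu_0}(z)\leq U_{\tilde\nu_0}(z/\rho_1)<U_{\tilde\nu_0}(z/\rho_+)\,.$$
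Step 2 then contradicts the definition of $\rho_+$. \QED

\section{Self-similar solutions}

\subsection{The critical profile}

We can now prove the scaling hypothesis. Recall that $\hat\mu_t$ is the mass distribution at time $t$ in units of the typical size.

\begin{theorem}\label{T1}
There are a number $v_*>1$ and a profile $\pi_*$ with rate $v_*$, with $s(\pi_*)=1$ and finite moments of all positive orders, such that the following hold with $\gamma_*:=v_*/(v_*-1)$.

\noindent{\rm (i)} If $H_0(z)=o(z^{1-\gamma_*})$ as $z\to\infty$, in particular if $\int x^{\gamma_*}c_0(\dd x)<\infty$, then $\hat\mu_t\to\pi_*$ as $t\to\infty$.

\noindent{\rm (ii)} If $H_0(z)=O(z^{1-\gamma})$ for some $\gamma>\gamma_*$, then moreover $\e^{-v_*t}s(t)$ converges to a limit in $(0,\infty)$.

\noindent{\rm (iii)} Every solution satisfies $\liminf_{t\to\infty}\e^{-v_*t}s(t)>0$.
\end{theorem}

\proof Suppose first that $\mu_0$ has bounded support. For $k>k_0$ and $z\geq s(t)$, \eqref{tail} and \eqref{speed} give
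$$H_t(z)\leq C\e^{(k+1)t}z^{-k}+C(s(t)/z)^k\leq C(s(t)/z)^k\,.$$
So the solution is light, and so are its limit points. Let $\nu$ be one of them. By Lemma \ref{L10}(i), $\nu_{t+\tau}=D_{\rho(\tau)}\nu_t$ for all $t$ and $\tau$, where $\rho$ is continuous and multiplicative. Hence $\rho(\tau)=\e^{v_*\tau}$, with $v_*\geq1+a$ by \eqref{speed}, and $\pi_*:=\nu_0$ is a profile. Its moments are finite because $\nu$ is light with any exponent. By Lemma \ref{L10}(i) again, $\nu$ is the only light eternal solution with typical size $1$ at time $0$. In particular $\hat\mu_t\to\pi_*$.

Next, consider any solution such that $\hat\mu_t\to\pi_*$ and $H_t(z)\leq C(s(t)/z)^k$ for some $k>\gamma_*-1$. This includes the preceding case. We claim that $S(t):=\e^{-v_*t}s(t)$ has a limit in $(0,\infty)$. Choose $\kappa\in(\gamma_*-1,k)$ and $v<v_*$ with $\kappa(v-1)>1$. By the continuity of the flow, $s(t+1)/s(t)\to\e^{v_*}$. So assumption (a) holds for the pair formed by $\mu$ and any dilate of $\nu$, in either order. Given $\varepsilon\leq\varepsilon_0$, we have $|U_{\hat\mu_{t_0}}-U_{\pi_*}|\leq\varepsilon w$ for all large $t_0$. Applying Lemma \ref{L8} twice, we obtain
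$$\e^{-B\varepsilon}S(t_0)\leq\liminf_{t\to\infty}S(t)\leq\limsup_{t\to\infty}S(t)\leq\e^{B\varepsilon}S(t_0)\,,$$
and the claim follows.

Any $\mu_0$ dominates its image under $x\mapsto\min(x,1)$ for the order $\preceq$. Thus (iii) follows from Lemma \ref{L2} and the case of bounded support.

Finally, suppose that $H_0(z)=O(z^{1-\gamma})$ with $\gamma\geq\gamma_*$, and take $k>\max(k_0,\gamma)$. Since $v_*(\gamma-1)\geq\gamma$, \eqref{tail} and (iii) give for $z\geq s(t)$
$$H_t(z)\leq C\e^{\gamma t}z^{1-\gamma}+C(s(t)/z)^k\leq C(s(t)/z)^{\gamma-1}\,,$$
so the solution is tight. Under the assumption of (i), we deduce from (iii) that $\e^tH_0(zs(t)\e^{-t})\to0$ for every $z>0$. By Lemma \ref{L7}(ii), every limit point has L\'evy measure $0$. It is therefore light, and equal to $\nu$. This proves (i), and (ii) then follows from the claim above. \QED

\subsection{The other profiles and their domains of attraction}

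Recall that a positive function $H$ varies regularly at infinity with index $\beta$ if $H(\lambda z)/H(z)\to\lambda^\beta$ as $z\to\infty$ for every $\lambda>0$. The convergence is then locally uniform in $\lambda$. Moreover Potter's bounds hold: for every $\eta>0$, the ratio is at most $2\max(\lambda^{\beta-\eta},\lambda^{\beta+\eta})$ when $z$ and $\lambda z$ are large enough. See Section 1.5 in \cite{BGT}.

\begin{theorem}\label{T2}
{\rm (i)} There is a profile with rate $v$ if and only if $v\geq v_*$. There is then exactly one with typical size $1$, denoted by $\pi_v$, and $\pi_{v_*}=\pi_*$. For $v>v_*$, there is $A_v>0$ such that
$$H_{\pi_v}(z)\sim A_vz^{1-\gamma}\quad\hbox{as }z\to\infty\,,\qquad\hbox{where }\gamma=\frac v{v-1}\in(1,\gamma_*)\,.$$

\noindent{\rm (ii)} Let $v>v_*$. Then $\hat\mu_t\to\pi_v$ if and only if $H_0$ varies regularly at infinity with index $1-\gamma$. In that case, $\e^tH_0(s(t)\e^{-t})\to A_v$.

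\noindent{\rm (iii)} If $D_{1/r(t)}\mu_t$ converges in $\PP$ as $t\to\infty$ for some positive function $r$, then $\hat\mu_t\to\pi_v$ for some $v\geq v_*$.
\end{theorem}

\proof Fix $v>v_*$. Let $\mathcal E_v$ be the class of tight eternal solutions with $s(t)\asymp\e^{vt}$ on $\R$, whose L\'evy measure satisfies \eqref{power} with some $A>0$. If two elements of $\mathcal E_v$ have the same constant $A$, then by Lemma \ref{L7}(iii) we may apply Lemma \ref{L10}(ii) with $\rho_0=1$, in either order. Hence they coincide. It follows that any two elements of $\mathcal E_v$ are dilates of one another. It also follows that each of them is fixed by the maps $S^v_\tau$, and so comes from a profile with rate $v$.

Now suppose that $H_0$ varies regularly with index $1-\gamma$. Put $\sigma(t)=s(t)\e^{-t}$, which is continuous and tends to infinity, and $A(t)=\e^tH_0(\sigma(t))$. By \eqref{back}, $A(t)$ is bounded. For $k>\max(k_0,\gamma)$, Potter's bounds show that $\int f_k(x/z)\,\mu_0(\dd x)\leq CH_0(z)$ for large $z$. So \eqref{tail} gives, for $z\geq1$ and large $t$,
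$$H_t(zs(t))\leq C\e^tH_0(z\sigma(t))+Cz^{-k}\leq Cz^{(1-\gamma)/2}\,,$$
and the solution is tight. Let $\nu$ be a limit point along a sequence $t_n\to\infty$ such that $A(t_n)\to A$. By Lemma \ref{L7}(ii), its L\'evy measure has tail $Az^{1-\gamma}$. By regular variation,
\begin{equation}\label{ratio}
\frac{A(t_n+t)}{A(t_n)}\longrightarrow\e^{\gamma t}s(\nu_t)^{1-\gamma}\,,\qquad t\in\R\,.
\end{equation}

We check that $\inf_{t\geq0}A(t)>0$. Otherwise, as $A(t)$ is bounded away from $0$ on compact intervals, we can choose $t_n\to\infty$ with $A(t_n)\to0$ and $A(t_n)\leq2\inf_{[0,t_n]}A$. Then $\nu$ is light, so $s(\nu_t)=\e^{v_*t}$. The right side of \eqref{ratio} equals $\e^{(\gamma-1)(v-v_*)t}$, which is less than $1/2$ for very negative $t$. This contradicts the choice of $t_n$.

So $A(t)\asymp1$, and \eqref{ratio} shows that every limit point belongs to $\mathcal E_v$. In particular this class is not empty. We write $\pi_v$ for the corresponding profile with typical size $1$, and $A_v$ for its constant in \eqref{power}. We have shown that $\hat\mu_t\to\pi_v$ and $A(t)\to A_v$. The tail of $\pi_v$ is given by Lemma \ref{L7}(iii).

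To finish the proof of (i), let $\pi$ be any profile, with rate $v$. Theorem \ref{T1}(iii) gives $v\geq v_*$. The corresponding solution is tight and fixed by the maps $S^v_\tau$, so \eqref{power} holds. If $A=0$, the solution is light, and so $v=v_*$ and $\pi$ is a dilate of $\pi_*$. If $A>0$ and $v>v_*$, the solution belongs to $\mathcal E_v$. Finally, suppose that $A>0$ and $v=v_*$. By Lemma \ref{L7}(iii), we can apply Lemma \ref{L10}(ii) with $\rho_0=0$ to the solutions started from $\pi_*$ and $\pi$. This gives $\pi_*\preceq D_\rho\pi$ for all $\rho>0$, which is absurd.

Under the assumption of (iii), $s(t)/r(t)$ has a limit in $(0,\infty)$, so $\hat\mu_t$ converges to some $\pi\in\PP$. Let $(\nu_\tau)_{\tau\geq0}$ be the solution started from $\pi$. By Lemma \ref{L2}, $D_{1/s(t)}\mu_{t+\tau}\to\nu_\tau$, and hence $\nu_\tau=D_{\rho(\tau)}\pi$ with $\rho(\tau)=\lim s(t+\tau)/s(t)$. As $\rho$ is continuous and multiplicative, $\pi$ is a profile. This proves (iii).

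If this profile is $\pi_v$ with $v>v_*$, then the solution is tight and its only limit point is $(D_{\e^{vt}}\pi_v)_{t\in\R}$. Lemma \ref{L7}(ii) gives $\e^tH_0(z\sigma(t))\to A_vz^{1-\gamma}$ for all $z>0$. Since $\sigma$ is continuous and tends to infinity, $H_0$ varies regularly with index $1-\gamma$. This completes the proof of (ii). \QED

\subsection{Exponents and examples}

The rate of a profile also governs its behaviour at small sizes.

\begin{corollary}\label{C1}
{\rm (i)} We have $3/2<v_*\leq2$, that is $2\leq\gamma_*<3$. Further, $v_*=2$ if and only if $K(x,y)=x+y$.

\noindent{\rm (ii)} For every $v\geq v_*$, the function $z\mapsto\pi_v((0,z])$ varies regularly at $0$ with index $1/v$.
\end{corollary}

\proof For a profile $\pi$ with rate $v$, equation \eqref{eqU} reads $vE_\pi=J_\pi$. In particular $E_\pi$ is continuous, so $\pi$ has no atoms.

(i) Integrating the identity $v_*E_{\pi_*}=J_{\pi_*}$ against $2\,\dd z$ and against $6z\,\dd z$, we get
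$$v_*\int x\,\dd\pi_*=\iint K\,\dd\pi_*\dd\pi_*\,,\qquad2v_*\int x^2\,\dd\pi_*=\frac32\iint(x+y)K\,\dd\pi_*\dd\pi_*\,.$$
Since $(x+y)K>x^2+y^2$ for $x\neq y$, the second identity gives $v_*>3/2$. The first gives $v_*\leq2$, with equality if and only if $K=x+y$ almost everywhere for $\pi_*\otimes\pi_*$. In that case the convex function $K(x,1)-x-1\leq0$ attains its maximum at an interior point, so it vanishes identically.

(ii) Put $m(x)=\min(1,z/x)$ and $V(z)=1-U_\pi(z)=\int m\,\dd\pi$, so that $zV'=E_\pi=J_\pi/v$. One checks that $|m(x)-m(y)|\leq j_z(x,y)\leq m(x)+m(y)$. Hence for every $\eta>0$,
$$0\leq V(z)-J_\pi(z)\leq\iint\min(m(x),m(y))\,\dd\pi\,\dd\pi\leq2\pi((0,\eta])V(z)+z/\eta\,.$$
The first inequality gives $zV'\leq V/v$, so $V(z)\geq V(1)z^{1/v}$ for $z\leq1$, and $z=o(V(z))$ as $z\to0$. The last one then gives $zV'/V\to1/v$. Thus $V$ varies regularly with index $1/v$, and $\pi((0,z])=V-zV'\sim(1-1/v)V$. \QED

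In the usual notation $c(\dd x)\approx x^{-\tau}\dd x$ for small sizes, the critical profile has $\tau=2-1/v_*\in(4/3,3/2]$. For the additive kernel, we recover $v_*=\gamma_*=2$, $\tau=3/2$, and the family of profiles with rates $v\geq2$ described in \cite{Eternal,MP}.

Consider next $K(x,y)=\max(x,y)$. This is the rate at which two particles merge when the larger one grabs the smaller, using a number of arms proportional to its size. Start from a unit concentration of monomers, so that \eqref{smol} is the discrete system for the concentrations $c_t(m)$, $m\geq1$. By Theorem \ref{T1}, there is a constant $b>0$ such that
$$\lim_{t\to\infty}\ \sum_{m\leq bz\e^{v_*t}}m\,c_t(m)=\pi_*((0,z])\,,\qquad z>0\,.$$
Here $3/2<v_*<2$. Since $\gamma_*<3$, the same limit holds, with another constant $b$, for all initial concentrations with unit mass and a finite third moment.

On the other hand, let $c_0(m)$ be proportional to $m^{-1-\gamma}$ with $2<\gamma<\gamma_*$. The second moment is finite, and yet Theorem \ref{T2} shows that the solution is attracted by a profile with a power tail, and grows at the larger rate $\gamma/(\gamma-1)$. The same happens for every non-additive kernel in our class. In particular, the order $\gamma_*$ in Theorem \ref{T1}(i) cannot be lowered.

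\medskip
\noindent{\bf Remark.} Two questions are not answered here. First, we have not determined the exact boundary of the domain of attraction of $\pi_*$. By analogy with \cite{MP}, we expect the criterion to be the slow variation of $z\mapsto\int_0^zx^{\gamma_*}c_0(\dd x)$. Second, \eqref{key} fails for kernels that are not convex, such as the shear kernel $(x^{1/3}+y^{1/3})^3$, and our argument does not apply to them.

\end{document}
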